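\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eP}{e^{\rm P}}
\newcommand{\psiP}{\psi^{\rm P}}
\newcommand{\phiP}{\varphi^{\rm P}}
\newcommand{\rhoP}{\rho^{\rm P}}
\newcommand{\EP}{\mathcal{E}^{\rm P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\DeclareMathOperator{\infspec}{inf\,spec}

\begin{document}

\title[Mass shell of the Nelson polaron]{The mass shell of the renormalized Nelson polaron at strong coupling and at large momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study a particle coupled to a massless scalar field, with neither an ultraviolet nor an infrared cutoff. For strong coupling we show that the energy--momentum relation is that of a classical solitary wave at all momenta, prove the Landau--Pekar formula for the effective mass, and find the first quantum correction to the energy. For every coupling constant $\alpha>0$ we show that $E_P=|P|-(\frac1{12}+o(1))\alpha^2\ln^2|P|$ as $|P|\to\infty$.
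\end{abstract}

\maketitle

\section{Introduction and main results}

An electron that is strongly coupled to a quantized field digs a potential well, which it has to carry along when it moves. Landau and Pekar \cite{LP} proposed to compute the resulting mass by treating the field as classical. For Fr\"ohlich's optical polaron this picture has by now been confirmed. The energy was determined in \cite{DV,LT}, and its quantum correction in \cite{BS1}. Lieb and Seiringer \cite{LS} showed that the mass diverges, rates were obtained in \cite{BP,Se,BMSV}, and the Landau--Pekar formula was finally established by Brooks and Seiringer \cite{BS2} and Brooks \cite{Br}.

Fr\"ohlich's phonons have an energy gap, do not propagate, and need no renormalization. Here we treat the basic model that has none of these three properties. It is Nelson's model \cite{Ne} with massless bosons, known in solid state physics as the piezoelectric polaron \cite{MH}. Its mass shell has been analyzed for weak coupling and small momentum \cite{BDP}. For strong coupling the ground state energy is known to be of order $-\alpha^2$ \cite{Bl,MM}. We are not aware of earlier theorems on the constant, on the mass, or on the momentum dependence in this regime. (For models with regular interactions, see \cite{MS}.)

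In units in which the bare mass is $1/2$ and the speed of the bosons is $1$, the Hamiltonian at total momentum $P\in\R^3$ is
\begin{multline}\label{HP}
H_P^\Lambda=(P-P_f)^2+H_f-\sqrt\alpha\int dk\,w(k)\chi(k/\Lambda)\big(a_k+a_k^\dagger\big)\\
+\alpha\int dk\,\frac{w(k)^2\chi(k/\Lambda)^2}{k^2+|k|}\,.
\end{multline}
It acts on the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$. Here $H_f=\int dk\,|k|a_k^\dagger a_k$, $P_f=\int dk\,k\,a_k^\dagger a_k$, and $w(k)=(2\pi^2|k|)^{-1/2}$. The cutoff function $\chi$ is either the indicator function of the unit ball or $e^{-|k|/2}$. The last term in \eqref{HP} is Nelson's counterterm. The limit
\begin{equation}\label{EP}
E_P=\lim_{\Lambda\to\infty}\infspec H_P^\Lambda
\end{equation}
exists and is independent of $\chi$; see \cite{Ne,Ca,DH} and the end of Section~\ref{s:shell}. It is the bottom of the spectrum of the renormalized Hamiltonian, and $P\mapsto E_P$ is called the mass shell.

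Since the field propagates, a moving polaron is deformed. Classically, a real density $\rho$ with velocity $v$, $|v|<1$, has the self-interaction
\begin{equation}
D_v(\rho)=\frac1{2\pi^2}\int dk\,\frac{|\tilde\rho(k)|^2}{k^2-(v\cdot k)^2}\,,\qquad \tilde\rho(k)=\int dx\,\rho(x)e^{-ik\cdot x}\,.
\end{equation}
In position space its kernel is $((1-v^2)x^2+(v\cdot x)^2)^{-1/2}$. The classical energy at momentum $p$ is
\begin{equation}\label{ep}
e(p)=\inf_{\|\psi\|_2=1}\ \sup_{|v|<1}\Big\{v\cdot p+\|\nabla\psi\|_2^2-D_v(|\psi|^2)\Big\}\,.
\end{equation}
In particular, $e(0)$ is the minimum $\eP<0$ of the Pekar functional $\EP(\psi)=\|\nabla\psi\|_2^2-D_0(|\psi|^2)$.

\begin{theorem}\label{t:shell}
Locally uniformly in $p\in\R^3$,
\begin{equation}
\lim_{\alpha\to\infty}\alpha^{-2}E_{\alpha^2p}=e(p)\,.
\end{equation}
\end{theorem}

A polaron of large momentum behaves classically even if the coupling is weak.

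\begin{theorem}\label{t:fast}
For every $\alpha_0>0$, uniformly in $\alpha\ge\alpha_0$,
\begin{equation}
\lim_{|p|\to\infty}\frac{|p|-\alpha^{-2}E_{\alpha^2p}}{\ln^2|p|}=\frac1{12}\,.
\end{equation}
\end{theorem}

Together the two theorems show that the ratio of $|P|-E_P$ to its classical value $|P|-\alpha^2e(P/\alpha^2)$ tends to $1$ as $\alpha\to\infty$, uniformly in $P\in\R^3$. It also tends to $1$ as $|P|\to\infty$ for any fixed $\alpha>0$. An asymptotically linear shell, with self-trapping near the speed of sound, has long been predicted in the physics literature \cite{WGT,VE}. For Fr\"ohlich's model, in contrast, $E_P$ is constant beyond a finite momentum \cite{Sch}.

Theorem~\ref{t:shell} concerns momenta of order $\alpha^2$, and does not by itself determine the curvature at the origin. We define the effective mass $m$ by
\begin{equation}\label{mdef}
\frac1{2m}=\lim_{P\to0}\frac{E_P-E_0}{P^2}\,.
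\end{equation}
The limit exists by Lemma~\ref{l:concave} below. The Landau--Pekar formula for this model is the following.

\begin{theorem}\label{t:mass}
The effective mass satisfies
\begin{equation}
\lim_{\alpha\to\infty}\alpha^{-2}m=\tfrac43|\eP|\,.
\end{equation}
\end{theorem}

Thus $m/|E_0|\to4/3$. Indeed, the classical mass is $2/3$ of the field energy, and by the virial theorem the field energy is twice the binding energy. Our last result shows that the first quantum correction to the energy is a logarithm left over from the renormalization.

\begin{theorem}\label{t:log}
As $\alpha\to\infty$,
\begin{equation}
E_0=\eP\alpha^2+\frac2\pi\,\alpha\ln\alpha+o(\alpha\ln\alpha)\,.
\end{equation}
\end{theorem}

We do not obtain rates of convergence in Theorems~\ref{t:shell} and~\ref{t:mass}, nor the term of order $\alpha$ in Theorem~\ref{t:log}.

Let us describe the proofs and their sources. We apply Nelson's dressing transformation and localize the electron as in \cite{LT}. We then bound the field energy from below by a function of the local field configuration, in the spirit of \cite{LL}. This leaves a classical problem for each configuration. Since we do not know whether $e$ is convex, we let the Lagrange multiplier $v$ depend on the configuration. As $|v|\to1$, $D_v$ turns into a one-dimensional contact interaction of logarithmic strength. This gives Theorem~\ref{t:fast}; a similar reduction occurs in strong magnetic fields \cite{FG}.

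As in \cite{BS2}, the upper bound on $m$ follows from Theorem~\ref{t:shell} and Polzer's concavity argument \cite{Po}. For the lower bound we modify a low-energy state at $P=0$, as in \cite{LS}. Following \cite{Br}, we multiply it by $e^{iP\cdot Z}$, where $Z$ is a center of the boson cloud. Our $Z$ is the centroid of a level set in a window around the electron. Futakuchi \cite{Fu} used such a centroid, with an Agmon estimate, to bound the Pauli--Fierz mass from below. We filter the field first, which produces the sharp constant. No ground state is needed, and in fact there is none \cite{DH}. Theorem~\ref{t:log} uses a Born--Oppenheimer decomposition, as in \cite{FS}.

The four theorems are proved in turn in the next four sections.

\section{Proof of Theorem~\ref{t:shell}}\label{s:shell}

We put $h=1/\alpha$, choose the sharp cutoff, and restore the electron coordinate $x$. After rescaling lengths and $\Lambda$, the operator $\alpha^{-2}H_P^\Lambda$ is the fiber at $\PP=P/\alpha^2$ of
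\begin{equation}
\HH=-\Delta+hH_f-\varphi^\Lambda(x)+\Sigma_\Lambda\,,\qquad \PP=h(-i\nabla+P_f)\,.
\end{equation}
Here $\Sigma_K=\frac{2h}\pi\ln(1+K/h)$ and
\begin{equation}
\varphi^K(x)=\sqrt h\int_{|k|\le K}dk\,w(k)\big(e^{ik\cdot x}a_k+e^{-ik\cdot x}a_k^\dagger\big)\,.
\end{equation}
Let $e_h(p)$ be the bottom of the spectrum of the fiber $\PP=p$. All our estimates will be uniform in large $\Lambda$, and therefore apply to the limit $\alpha^{-2}E_{\alpha^2p}$. We write $\langle\,\cdot\,\rangle$ for expectation values.

The function $e_h$ is radial. Adding a boson in an arbitrarily narrow wave packet of momentum $k$ changes $\PP$ by $hk$ and the energy by $h|k|$, hence
\begin{equation}\label{lip}
|e_h(p)-e_h(p')|\le|p-p'|\,.
\end{equation}
By continuity of $e_h$, for all $p$ and $\eps>0$ there is a unit vector whose joint spectral support for $(\PP,\HH)$ lies within distance $\eps$ of $(p,e_h(p))$. We call it an \emph{$\eps$-ground state at $p$}.

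For real $f$ let $G_f=\sqrt h\,w\tilde f$ and $\varphi(f)=a(G_f)+a^\dagger(G_f)$, with $a(G)=\int dk\,\overline{G(k)}a_k$. We use the Schr\"odinger representation. In it $\varphi$ is a Gaussian random field, $\varphi^K$ is a smooth function, and $hH_f$ is the Dirichlet form $4\pi h^2\,\mathbb E\|\delta\Psi/\delta\varphi\|_2^2$. For a bounded real function $F(x,\varphi)$ with a gradient of at most linear growth, the IMS formula reads
\begin{equation}\label{ims}
\langle F\Psi|\HH|F\Psi\rangle=\Rea\langle F^2\Psi|\HH|\Psi\rangle+\langle\Psi|\Gamma(F)|\Psi\rangle\,,
\end{equation}
where
\begin{equation}
\Gamma(F)=|\nabla_xF|^2+4\pi h^2\|\delta F/\delta\varphi\|_2^2\,.
\end{equation}
The same formula without $\Gamma$ holds for $\PP$, which is a derivation. Lipschitz continuity in $\varphi$ always refers to the $L^2$-norm.

For real classical fields $u\in\dot H^1(\R^3)$ we set
\[
\|u\|_v^2=\frac1{16\pi}\int\big(|\nabla u|^2-(v\cdot\nabla u)^2\big)\,,\qquad \omega_v(k)=|k|-v\cdot k\,.
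\]
For real $\rho$ the function $|\tilde\rho|$ is even, and
\begin{equation}\label{dual}
D_v(\rho)=\sup_u\Big\{\int\rho u-\|u\|_v^2\Big\}=\int dk\,\frac{w^2|\tilde\rho|^2}{\omega_v}\,.
\end{equation}
For normalized $\psi$, with $u_\psi=2|x|^{-1}*|\psi|^2$, let
\begin{equation}\label{F}
\F(\psi,u)=\|\nabla\psi\|_2^2-\int u|\psi|^2+\|u\|_0^2=\EP(\psi)+\|u-u_\psi\|_0^2\,.
\end{equation}
Since $D_0(|\psi|^2)\le\|\nabla\psi\|_2$, we have
\begin{equation}\label{coer}
\|\nabla\psi\|_2^2+\|u\|_0^2\le2\F(\psi,u)+C\,.
\end{equation}
Finally, we put
\[
N_v=h\int dk\,\omega_v(k)a_k^\dagger a_k\,,\qquad g_v=\frac1{|v|}\ln\frac{1+|v|}{1-|v|}\,,\qquad g_0=2\,.
\]
We write $N_v^\le$ and $N_v^>$ for the parts of $N_v$ with $|k|\le K$ and $|k|>K$.

We need three lemmas, which are proved at the end of the section. The first is Nelson's transformation, with bounds that are uniform in $h$ and explicit in $v$.

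\begin{lemma}\label{l:uv}
For $K\le\Lambda$ there is a unitary $U$, commuting with $\PP$, with $x$, and with the modes $|k|\le K$, such that
\begin{equation}\label{HK}
\HH_K:=U\HH U^*=-\Delta+hH_f-\varphi^K(x)+\Sigma_K+\mathcal R\,.
\end{equation}
Here
\begin{equation}\label{R}
\langle\mathcal R\rangle=-4\Rea\langle-i\nabla\Psi|A\Psi\rangle+2\Rea\langle A^2\rangle+2\|A\Psi\|^2\,,
\end{equation}
with $A=a(kB_x)$ and
\[
B_x(k)=\frac{\sqrt h\,w(k)e^{-ik\cdot x}}{k^2+h|k|}\,1_{K<|k|\le\Lambda}\,.
\]
If $|v|<1$ and $K\ge g_v$, then
\begin{equation}\label{Abound}
\|A\Psi\|^2\le\frac{g_v}{\pi K}\langle N_v^>\rangle\,,\qquad |\langle A^2\rangle|\le C\Big(\frac{g_v}K\Big)^{1/2}\langle N_v^>+h\rangle\,.
\end{equation}
In particular, $\pm\mathcal R\le C(g_v/K)^{1/2}(-\Delta+N_v+h)$.
\end{lemma}

Note that \eqref{ims} remains valid for $\HH_K$ if $F$ depends only on $x$ and $\varphi^K$.

\begin{lemma}\label{l:field}
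Let $q(u)=\sum_i(\int f_iu)^2$ with real $f_i$, and assume that $q(u)\le\|u\|_v^2$ for all $u\in\dot H^1$. Then $N_v\ge q(\varphi)-2\langle\Omega|q(\varphi)|\Omega\rangle$.
\end{lemma}

\begin{lemma}\label{l:local}
Let $\eta>0$ be small, $|v|\le1-\eta$, $\eta^{-3}\le K\le h^{-1/10}$ and $1\le R\le h^{-1/10}$. For $y\in\R^3$ put
\[
\phi_y=\zeta(\cdot-y)\varphi^K\,,\qquad \zeta(x)=\big[1-\eta^2\ln_+(|x|/6R)\big]_+\,.
\]
If $h$ is small, depending only on $\eta$, then on vectors supported in $|x-y|\le6R$
\begin{equation}\label{local}
\HH_K-v\cdot\PP\ge-\Delta-\phi_y(x)+\|\phi_y\|_v^2-C\eta\big(-\Delta+\|\phi_y\|_0^2+1\big)\,.
\end{equation}
The map $\varphi\mapsto\phi_y$ is bounded from $L^2$ to $\dot H^1$, with norm at most $CK$.
\end{lemma}

The right side of \eqref{local} can be estimated for each field configuration separately. Suppose, in particular, that for almost every field the normalized function $\psi\propto\Psi(\cdot,\varphi)$ satisfies $\F(\psi,\phi_y)\ge\eP+c$, where $0\le c\le1$. Then \eqref{local} and \eqref{coer} give, for the unit vector $\Psi$,
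\begin{equation}\label{gap}
\langle\HH_K\rangle\ge\eP+c-C\eta\,.
\end{equation}

We now prove Theorem~\ref{t:shell}. By \eqref{lip} it suffices to consider a fixed $p$.

\smallskip\noindent\emph{Upper bound.}
Let $\psi\in H^1$ be real and normalized, and $\rho=\psi^2$. Consider the product of $\psi$ with the coherent state of amplitude $1_{\kappa\le|k|\le K}\,G_\rho/(h\omega_v)$, where $\kappa>0$. In this state $\langle\mathcal R\rangle=0$, and
\begin{equation}\label{trial}
\langle\HH_K-v\cdot\PP\rangle=\|\nabla\psi\|_2^2-D_v^{\kappa,K}(\rho)+\Sigma_K\,,\qquad\langle\PP\rangle=\nabla_vD_v^{\kappa,K}(\rho)\,.
\end{equation}
The superscripts restrict the $k$-integral in \eqref{dual} to $\kappa\le|k|\le K$. The variance of $\PP$ is $O(h)$.

Since $\tilde\rho(0)=1$, we have $D_v(\rho)\to\infty$ as $|v|\to1$. The supremum in \eqref{ep} is therefore attained, at a point where $\nabla_vD_v(\rho)=p$. We use this $v$. By \eqref{lip},
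\[
e_h(p)\le\langle e_h(\PP)\rangle+\langle|\PP-p|\rangle\le\langle\HH_K\rangle+\langle|\PP-p|\rangle\,.
\]
We let $h\to0$, then $\kappa\to0$ and $K\to\infty$, and finally minimize over $\psi$. This gives $\limsup_{h\to0}e_h(p)\le e(p)$.

\smallskip\noindent\emph{Lower bound.}
Fix $\eta$, and let $K=\eta^{-3}$ and $R=\eta^{-1}$. Choose points $v_1,\dots,v_J$ with $|v_j|\le1-\eta$ such that every $v$ in the unit ball is within $2\eta$ of one of them. Put
\[
\mathcal G_v(u)=v\cdot p+\|u\|_v^2\,,\qquad \pi_j(u)^2=\frac{e^{\beta\mathcal G_{v_j}(u)}}{\sum_ie^{\beta\mathcal G_{v_i}(u)}}\,,\qquad\beta=\frac{\ln J}\eta\,.
\]
A probability vector with $J$ entries has entropy at most $\ln J$. Hence, with constants that may depend on $p$,
\begin{equation}\label{soft}
\sum_j\pi_j(u)^2\mathcal G_{v_j}(u)\ge\max_j\mathcal G_{v_j}(u)-\eta\ge\sup_{|v|\le1}\mathcal G_v(u)-C\eta(\|u\|_0^2+1)\,.
\end{equation}
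Moreover $\sum_j\Gamma(\pi_j(\phi_y))\le C_\eta h^2\|\phi_y\|_0^2$, by the last statement of Lemma~\ref{l:local}.

Let $\theta$ be real, smooth and supported in the unit ball, with $\int\theta^2=1$. Put $\theta_y(x)=R^{-3/2}\theta((x-y)/R)$ and $F_{y,j}=\theta_y(x)\pi_j(\phi_y)$. Let $\Psi$ be an $\eps$-ground state of $\HH_K$ at $p$. With $\bar v=\int dy\sum_jF_{y,j}^2v_j$, which satisfies $|\bar v|\le1$, we have
\[
\Big|\int dy\sum_j\langle F_{y,j}\Psi|v_j\cdot(\PP-p)|F_{y,j}\Psi\rangle\Big|=\big|\Rea\langle\bar v\Psi|(\PP-p)\Psi\rangle\big|\le\eps\,.
\]
Thus, after applying \eqref{ims}, we may replace $\HH_K$ by $\HH_K-v_j\cdot(\PP-p)$ in the $j$-th term, at the cost $\eps$. Lemma~\ref{l:local} and \eqref{soft} give, for small $h$,
\begin{multline*}
e_h(p)+2\eps\ge\int dy\,\Big\langle\theta_y\Psi\Big|-\Delta-\phi_y(x)+\sup_{|v|\le1}\mathcal G_v(\phi_y)\\
-C\eta\big(-\Delta+\|\phi_y\|_0^2+1\big)\Big|\theta_y\Psi\Big\rangle\,.
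\end{multline*}
For normalized $\psi$ and any $u$, the quantity $\|\nabla\psi\|_2^2-\int u|\psi|^2+\sup_v\mathcal G_v(u)$ is at least $e(p)$, by \eqref{dual}. It is also at least $\F(\psi,u)$, so that it controls the error term through \eqref{coer}. We conclude that $e_h(p)\ge e(p)-C\eta$ for small $h$. This proves Theorem~\ref{t:shell}, given the three lemmas.

\begin{proof}[Proof of Lemma~\ref{l:uv}]
Let $U=\exp(a(B_x)-a^\dagger(B_x))$. Then $Ua_kU^*=a_k+B_x(k)$. Since $|B_x|$ is even, $U(-i\nabla)U^*=-i\nabla-A-A^\dagger$. Expand $U\HH U^*$ and bring it to normal order, with $\nabla$ to the left of $A$ and to the right of $A^\dagger$. The kinetic and field energies produce the linear term $a((k^2+h|k|)B_x)+{\rm h.c.}$, which cancels the coupling to the modes $|k|>K$. The constants add up to $-\int(k^2+h|k|)|B_x|^2=\Sigma_K-\Sigma_\Lambda$. This gives \eqref{HK} and \eqref{R}.

Fix $x$ and let $f=kB_x$, so that $|f|^2\le h/(2\pi^2|k|^3)$. The angular integral of $|k|/\omega_v$ equals $2\pi g_v$, hence $\int|f|^2/(h\omega_v)\le g_v/(\pi K)$. The first bound in \eqref{Abound} follows from the Schwarz inequality.

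For the second, let $f_r=f1_{|k|\le r}$. By symmetry, for each component of $f$,
\[
\langle a(f)^2\rangle=2\int dk\,\overline{f(k)}\,\langle a^\dagger(f_{|k|})\Psi|a_k\Psi\rangle\,.
\]
For $r\ge K$ and a unit vector $\Psi$,
\[
\|a^\dagger(f_r)\Psi\|^2=\|a(f_r)\Psi\|^2+\|f_r\|_2^2\le\langle N_v^>\rangle+\tfrac{2h}\pi\ln(r/K)\,.
\]
We apply the Schwarz inequality with the weight $h\omega_v$ and use $\int_K^\infty r^{-2}\ln(r/K)\,dr=K^{-1}$. This gives the claim.
\end{proof}

The same computation applies in each fiber, and for either cutoff function. Fix $K$ so large that $\mathcal R$ has small relative bound. Applied to differences, the estimates above and dominated convergence show that the forms \eqref{HK} converge as $\Lambda\to\infty$, in norm relative to $-\Delta+hH_f+1$. The limit does not depend on $\chi$. This is Nelson's argument for the existence of \eqref{EP}.

\begin{proof}[Proof of Lemma~\ref{l:field}]
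By monotone convergence we may assume that the sum is finite. Let $\bar q=\langle\Omega|q(\varphi)|\Omega\rangle=\sum_i\|G_{f_i}\|_2^2$. The commutation relations and the Schwarz inequality give
\begin{align*}
\langle q(\varphi)\rangle-\bar q&=2\Rea\int dk\,\Big\langle\sum_iG_{f_i}(k)\varphi(f_i)\Psi\Big|a_k\Psi\Big\rangle\\
&\le\tfrac12\langle N_v\rangle+2\Big\langle D_v\Big(\sum_i\varphi(f_i)f_i\Big)\Big\rangle\,.
\end{align*}
Here we used that the $\varphi(f_i)$ are commuting real variables. By \eqref{dual} and the assumption, $D_v(\sum_ic_if_i)\le\frac14\sum_ic_i^2$. The last term is thus at most $\frac12\langle q(\varphi)\rangle$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:local}]
Let $y=0$. Since $g_v\le2/\eta$ and $\Sigma_K\ge0$, Lemma~\ref{l:uv} gives, for $h\le\eta$,
\[
\HH_K-v\cdot\PP\ge(1-C\eta)(-\Delta+N_v)-\varphi^K(x)-C\eta\,.
\]
We have $|\nabla\zeta|\le\eta^2/|x|$ and $\|u\|_v^2\ge\eta\|u\|_0^2$. By Hardy's inequality,
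\[
\|\zeta u\|_v\le\|u\|_v+2\eta^2\|u\|_0\le(1+2\eta)\|u\|_v\,.
\]
For $v=0$ this proves the last statement of the lemma. It also shows that Lemma~\ref{l:field} applies to $q(\varphi)=(1+2\eta)^{-2}\|\phi_0\|_v^2$. The vacuum expectation of this form is at most $C_\eta hK^4R^3\le C_\eta h^{3/10}$. Since $\varphi^K(x)=\phi_0(x)$ for $|x|\le6R$, we obtain \eqref{local}.
\end{proof}

\section{Proof of Theorem~\ref{t:fast}}

Let $h\le1/\alpha_0$ and $v=(1-\tau,0,0)$. We write $g=g_v=\ln(1/\tau)+O(1)$. We shall show that, as $\tau\to0$,
\begin{equation}\label{sonic}
\infspec(\HH-v\cdot\PP)=-\big(\tfrac1{12}+o(1)\big)g^2\,,
\end{equation}
uniformly in $h$ and in $\Lambda\ge g^2$.

We first deduce the theorem. By \eqref{lip}, the function $\ell(s)=s-e_h(s,0,0)$ is non-decreasing. The left side of \eqref{sonic} equals $-\ell^*(\tau)$, where $\ell^*(\tau)=\sup_{s\ge0}(\ell(s)-\tau s)$. Hence $\ell(s)\le\ell^*(1/s)+1$. For the converse let $s$ be large and $\tau=s^{-1}\ln^3s$. For $s'\ge s$,
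\[
\ell(s')-\tau s'\le\ell^*(1/s)-(\ln^3s-1)s'/s<0\,.
\]
The supremum defining $\ell^*(\tau)>0$ can thus be restricted to $s'\le s$, and $\ell^*(\tau)\le\ell(s)$. By \eqref{sonic}, both bounds on $\ell(s)$ equal $(\frac1{12}+o(1))\ln^2s$.

To prove \eqref{sonic} we put $K=g^{5/4}$ and $\eta=g^{-1/8}$, and write $k=(k_1,k_\perp)$. We use the well-known one-dimensional identity
\begin{equation}\label{oned}
\min_{\|\psi\|_2=1}\int_\R\big(|\psi'|^2-g|\psi|^4\big)=-\frac{g^2}{12}\,,
\end{equation}
where the minimum is attained for $\psi^2=\frac g4\cosh^{-2}(gx/2)$.

\smallskip\noindent\emph{Upper bound.}
We apply \eqref{trial} with $\kappa=1$ and $\psi=\psi_1(x_1)\psi_\perp(x_\perp)$. Here $\psi_1$ is the minimizer in \eqref{oned} and $\psi_\perp$ is a fixed normalized Gaussian. In $D_v^{\kappa,K}$ we keep only the region $1\le|k_1|\le K/2$, $|k_\perp|\le1/g$. There the Fourier transform of $\psi_\perp^2$ is $1-o(1)$, and
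\[
\int_{|k_\perp|\le1/g}\frac{dk_\perp}{k_\perp^2+(1-v^2)k_1^2}\ge\pi\ln\frac1{2\tau K^2g^2}=(1-o(1))\pi g\,.
\]
Since $1\ll g\ll K$, Plancherel's identity gives $D_v^{\kappa,K}(\psi^2)\ge(1-o(1))g\int\psi_1^4$. As $\Sigma_K=O(\ln g)$, the upper bound in \eqref{sonic} follows.

\smallskip\noindent\emph{Lower bound.}
By Lemma~\ref{l:uv},
\[
\HH_K-v\cdot\PP\ge(1-C\eta)(-\Delta+N_v)-\varphi^K(x)-C/\eta\,.
\]
At a cost $O(1)$ we can localize the electron to a unit cube $I^3$. By translation invariance we take it to be centered at the origin.

Let $\phi(x_1)$ be the part of $\varphi^K(x_1,0,0)$ that comes from the modes with $|k_1|\ge1$. For $x\in I^3$, the coupling function of $\varphi^K(x)-\phi(x_1)$ is bounded in modulus by
\[
\sqrt h\,w(k)\big(\min\{2,|k_\perp|\}+1_{|k_1|<1}\big)1_{|k|\le K}\,,
\]
which is even in $k$. Completing the square, we obtain
\begin{align*}
\varphi^K(x)-\phi(x_1)&\le\eta N_v+\frac C\eta\int_{|k|\le K}dk\,\frac{\min\{1,k_\perp^2\}+1_{|k_1|<1}}{k_\perp^2+\tau k_1^2}\\
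&\le\eta N_v+C\eta^{-1}(K\ln K+g)=\eta N_v+o(g^2)\,.
\end{align*}

For $|k_1|\ge1$ we have
\[
\int_{|k_\perp|\le K}\frac{dk_\perp}{k_\perp^2+(1-v^2)k_1^2}\le\pi g'\,,\qquad g'=\ln(1+K^2/\tau)=(1+o(1))g\,.
\]
For a classical field $\varphi$, the Schwarz inequality in $k_\perp$ therefore gives $\int_\R\phi^2\le4g'\|\varphi\|_v^2$. Since $\langle\Omega|\phi(x_1)^2|\Omega\rangle\le ChK^2$, Lemma~\ref{l:field} yields
\[
N_v\ge\frac1{4g'}\int_I\phi^2-Cg^{3/2}\,.
\]
We drop the transverse kinetic energy and fix $x_\perp$ and the field. For normalized $\psi$ supported in $I$, minimizing over $\phi$ and using \eqref{oned} gives
\[
(1-C\eta)\Big(\int|\psi'|^2+\frac1{4g'}\int_I\phi^2\Big)-\int\phi|\psi|^2\ge-\frac{g'^2}{12(1-C\eta)^3}\,.
\]
This proves \eqref{sonic}, and hence Theorem~\ref{t:fast}.

\section{Proof of Theorem~\ref{t:mass}}

Let $\psiP$ be the positive radial minimizer of $\EP$. It is unique, and it and all its derivatives lie in $L^2$ \cite{Li}. Put $\rhoP=(\psiP)^2$ and $\phiP=u_{\psiP}$, and denote translates by a subscript. We use the following stability estimate, which is proved in \cite{FRS} on the basis of \cite{Li,Le}. There is a $c>0$ such that, for all normalized $\psi\ge0$,
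\begin{equation}\label{stab}
\EP(\psi)\ge\eP+c\inf_z\|\psi-\psiP_z\|_{H^1}^2\,.
\end{equation}
By \eqref{F}, for every $\delta'>0$ there is then a $c'>0$ such that
\begin{equation}\label{stab2}
\F(\psi,u)\le\eP+c'\ \Longrightarrow\ \inf_z\big\{\big\||\psi|-\psiP_z\big\|_2+\|u-\phiP_z\|_0\big\}<\delta'\,.
\end{equation}
Let $M=\frac43|\eP|$. By the virial theorem $\|\phiP\|_0^2=D_0(\rhoP)=2|\eP|$, and hence
\begin{equation}\label{M}
M=\tfrac23D_0(\rhoP)\,,\qquad\|\partial_1\phiP\|_2^2=8\pi M\,.
\end{equation}
The theorem will follow from two lemmas.

\begin{lemma}\label{l:concave}
$E_P$ is a concave and non-decreasing function of $P^2$.
\end{lemma}

\begin{lemma}\label{l:center}
Let $\sigma>0$, $0<\gamma\le1/10$ and $R=h^{-\gamma}$. There is a $K$ such that, for small $h$, there exists a Lipschitz function $Z$ of $x$ and $\varphi^K$, with values in $\R^3$, that has the following properties. The difference $Z-x$ is invariant under joint translations of electron and field, and $|Z-x|\le2R$. If $\eps$ is small enough, every $\eps$-ground state of $\HH_K$ at $0$ satisfies
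\begin{equation}
\langle\Gamma(Z_j)\rangle\le(1+\sigma)\frac{h^2}{2M}\,,\qquad j=1,2,3\,.
\end{equation}
\end{lemma}

Let $\Psi$ be such a state, and $\Psi_\pm=e^{\pm i|p|Z_1/h}\Psi$. Since $Z-x$ commutes with $\PP$, the momentum of $\Psi_\pm$ lies within $\eps$ of $(\pm|p|,0,0)$. In the average of the two energies the terms linear in $|p|$ cancel, so that
\[
e_h(p)-\eps\le\frac12\sum_\pm\langle\Psi_\pm|\HH_K|\Psi_\pm\rangle=\langle\HH_K\rangle+\frac{p^2}{h^2}\langle\Gamma(Z_1)\rangle\,.
\]
Letting $\eps\to0$ gives $e_h(p)\le e_h(0)+(1+\sigma)p^2/2M$ for all $p$. Since $\sigma$ is arbitrary, $\liminf_{\alpha\to\infty}\alpha^{-2}m\ge M$.

Conversely, Lemma~\ref{l:concave} shows that the limit in \eqref{mdef} is a supremum over $P$. By Theorem~\ref{t:shell}, for every $p\ne0$,
\begin{equation}\label{secant}
\liminf_{\alpha\to\infty}\frac{\alpha^2}{2m}\ge\frac{e(p)-\eP}{p^2}\,.
\end{equation}
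For small $v$, let $\psi_v\ge0$ minimize $\|\nabla\psi\|_2^2-D_v(\psi^2)$ up to an error $|v|^3$. Since $D_0\le D_v\le(1-v^2)^{-1}D_0$, these functions form a minimizing sequence for $\EP$ as $v\to0$. By \eqref{stab} they converge to $\psiP$ in $H^1$, up to translations. As $\rhoP$ is radial, it follows that
\[
D_v(\psi_v^2)-D_0(\psi_v^2)=\tfrac13v^2D_0(\rhoP)+o(v^2)=\tfrac12Mv^2+o(v^2)\,.
\]
The choice $v=p/M$ in \eqref{ep} now gives $e(p)\ge\eP+p^2/2M+o(p^2)$. Letting $p\to0$ in \eqref{secant}, we obtain $\limsup_{\alpha\to\infty}\alpha^{-2}m\le M$. It remains to prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{l:concave}]
We use the Gaussian representation of \cite{MV}, as Polzer \cite{Po} did for Fr\"ohlich's model. By \eqref{EP} it suffices to treat $H=H_P^\Lambda$ with $\chi(k)=e^{-|k|/2}$, and we may omit the counterterm. Let $X$ be Brownian motion with generator $\Delta$, started at $0$. By the Feynman--Kac formula (see \cite{DS}), $\langle\Omega|e^{-TH}|\Omega\rangle$ equals
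\[
\mathbb E\Big[e^{iP\cdot X_T}\exp\Big(\frac\alpha\pi\int_0^T\!\!\int_0^T\frac{ds\,dt}{|X_t-X_s|^2+(|t-s|+1/\Lambda)^2}\Big)\Big]\,.
\]
Expand the second exponential and write each factor as $b^{-1}=\int_0^\infty e^{-ub}du$. The result is a positive combination of characteristic functions of centered isotropic Gaussian vectors. It thus has the form $\int e^{-rP^2}d\nu_T(r)$ with a positive measure $\nu_T$ on $[0,\infty)$, and is log-convex and non-increasing in $P^2$.

It remains to see that $\infspec H=-\lim_{T\to\infty}T^{-1}\ln\langle\Omega|e^{-TH}|\Omega\rangle$. In the momentum representation of Fock space, all terms in the Dyson series of $e^{-TH}$ preserve positivity. Since the coupling function is strictly positive, so is $e^{-H}\Omega$. The vectors $\Psi$ with $|\Psi|\le Ce^{-H}\Omega$ for some $C$ are therefore dense. They satisfy $\langle\Psi|e^{-TH}|\Psi\rangle\le C^2\langle\Omega|e^{-(T+2)H}|\Omega\rangle$, which proves the claim.
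\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:center}]
\emph{Step 1: Definition of $Z$.}
By \eqref{M} we can choose a radial non-increasing $f\in C_c^\infty(\R^3)$, so close to $\phiP$ in $\dot H^1$ that $b=\int\partial_1f\,\partial_1\phiP>0$ and
\begin{equation}\label{opt}
\big\|b^{-1}\partial_1f\big\|_2^2<\frac{1+\sigma/2}{8\pi M}\,.
\end{equation}
The function $s_0=f*\phiP$ is smooth, radial and strictly decreasing to $0$, and $s_0(z)=s_0(0)-\frac b2z^2+O(|z|^4)$. For $r>0$ let $t$ be its value at $|z|=r$, and put
\[
\mu=\int(s_0-t)_+\,,\qquad\xi=\frac1\mu\int_{|z|<r}dz\,z_1f(\cdot-z)\,.
\]
As $r\to0$ we have $\mu\sim b\int_{|z|<r}z_1^2$, and hence $\xi\to-b^{-1}\partial_1f$ in $L^2$. We fix $r$ such that $\|\xi\|_2^2$ also obeys the strict bound \eqref{opt}.

Let $s=f*\varphi^K$ and $W=\min\{(s-t)_+,s_0(0)\}$, with $K$ to be chosen in Step~3. Let $\vartheta(z)=\min\{1,(2-|z|/R)_+\}$, and define
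\begin{equation}
Z=x+\frac{\int dz\,(z-x)\vartheta(z-x)W(z)}{\max\big\{\mu/2,\ \int dz\,\vartheta(z-x)W(z)\big\}}\,.
\end{equation}
Clearly $Z-x$ is translation invariant and $|Z-x|\le2R$. Moreover $\Gamma(Z_j)\le CR^8$ everywhere.

\smallskip\noindent\emph{Step 2: The good set.}
Let
\[
d=\inf_{z_0}\Big\{\frac{|z_0-x|}R+\sup_z\,\vartheta\Big(\frac{z-x}2\Big)\min\big\{|s(z)-s_0(z-z_0)|,1\big\}\Big\}\,.
\]
This function is Lipschitz in $x$ with constant $2/R$, and in $\varphi$ with constant $\|f\|_2$. Thus $\Gamma(d)\le CR^{-2}$.

Let $\delta$ be small and suppose that $d<\delta$. Then there is a $z_0$ with $|z_0-x|\le R/2$ such that $|s(z)-s_0(z-z_0)|<\delta$ for $|z-x|\le2R$. Within this window, the set $S=\{s>t\}$ lies between the two balls $\{s_0(\cdot-z_0)>t\pm\delta\}$. For large $R$ these balls are contained in $\{|z-x|<R\}$, where $\vartheta(z-x)=1$. Neither the truncation in $W$ nor the one in the denominator of $Z$ is active, so $Z=\int_SzW/\int_SW$. Consequently $\nabla_xZ=0$.

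Furthermore, $\delta Z_1/\delta\varphi$ is the projection onto $|k|\le K$ of
\[
\Big(\int_SW\Big)^{-1}\int_Sdz\,(z_1-Z_1)f(\cdot-z)\,,
\]
up to a contribution from the shell between the two balls. As $\delta\to0$, this contribution vanishes and the displayed function tends to $\xi(\cdot-z_0)$ in $L^2$, uniformly in the configuration. The other components are treated in the same way. We can therefore fix $\delta$, independently of $K$ and $h$, such that
\begin{equation}\label{good}
\Gamma(Z_j)\le(1+\sigma/2)\frac{h^2}{2M}\qquad\text{on }\{d<\delta\}\,.
\end{equation}

\smallskip\noindent\emph{Step 3: An energy gap.}
We claim that there are $K$ and $c>0$ such that, for small $h$,
\begin{equation}\label{bad}
\HH_K\ge e_h(0)+c\qquad\text{on vectors supported in }\{d\ge\delta/2\}\,.
\end{equation}
Localizing with the functions $\theta_y$ of Section~\ref{s:shell} costs $CR^{-2}$, so we may assume that $|x-y|\le R$. Then $s(z)=\int f(\cdot-z)\phi_y$ for all $z$ that enter the definition of $d$.

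Fix the field, and let $\psi$ be normalized and supported in the set where $|x-y|\le R$ and $d\ge\delta/2$. Suppose that $\F(\psi,\phi_y)\le\eP+c'$, with $c'$ as in \eqref{stab2} and $\delta'\le1/2$. Then there is a $z_0$ with $\|\phi_y-\phiP_{z_0}\|_0<\delta'$ such that $\psi$ does not vanish identically on the ball of radius $r_0$ around $z_0$. Here $r_0$ is an absolute constant. At the points $x$ of this ball with $\psi(x)\ne0$, \eqref{dual} gives
\[
d\le r_0/R+2D_0(f)^{1/2}\delta'\,.
\]
If $\delta'$ is small and $R$ is large, this is less than $\delta/2$, a contradiction.

Hence $\F(\psi,\phi_y)>\eP+c'$, where $c'$ does not depend on $\eta$ or $K$. We now choose $\eta$ small and $K=\eta^{-3}$. Since $\limsup_{h\to0}e_h(0)\le\eP$, the claim follows from \eqref{gap}.

\smallskip\noindent\emph{Step 4: The bad set is rare.}
Let $\Psi$ be an $\eps$-ground state at $0$. For $n\ge1$ and $0\le i\le n$, put $\delta_i=\frac\delta2(1+i/n)$ and $p_i=\langle1_{d\ge\delta_i}\rangle$. Let $F_i$ be the piecewise linear function of $d$ that rises from $0$ at $\delta_{i-1}$ to $1$ at $\delta_i$. By \eqref{bad} and \eqref{ims},
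\[
c\,p_i\le\langle F_i\Psi|\HH_K-e_h(0)|F_i\Psi\rangle\le\eps+C_nR^{-2}p_{i-1}\,.
\]
Iterating, we find $p_n\le C_n(R^{-2n}+\eps)$. Together with \eqref{good},
\[
\langle\Gamma(Z_j)\rangle\le(1+\sigma/2)\frac{h^2}{2M}+C_nR^8(R^{-2n}+\eps)\,.
\]
The lemma follows by choosing $n$ with $\gamma(2n-8)>2$.
\end{proof}

\section{Proof of Theorem~\ref{t:log}}

Fix $0<\gamma\le1/10$ and put $K=R=h^{-\gamma}$, so that $\Sigma_K=\frac2\pi(1+\gamma)h\ln(1/h)+o(h)$. We shall show that, for small $h$,
\begin{equation}\label{logclaim}
\big|\alpha^{-2}E_0-\eP-\Sigma_K\big|\le Ch\ln K\,,
\end{equation}
with $C$ independent of $\gamma$. Since $\ln K=\gamma\ln(1/h)$ and $\gamma$ is arbitrary, this implies the theorem.

Let $D^>$ denote the part of $D_0$ with $|k|>K$. Since $\psiP$ is smooth, $D^>(\rhoP)$ decays faster than any power of $K$. In particular it is $o(h)$.

\smallskip\noindent\emph{Upper bound.}
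We use \eqref{trial} with $\psi=\psiP$ and $v=0$. The distribution of $\PP$ in this state does not depend on $\Lambda$, so by \eqref{lip} we can let $\Lambda\to\infty$ in the inequality $\langle e_h(\PP)\rangle\le\langle\HH_K\rangle$. By Lemma~\ref{l:concave}, the limit of the left side is at least $\alpha^{-2}E_0$. Letting $\kappa\to0$ gives $\alpha^{-2}E_0\le\eP+D^>(\rhoP)+\Sigma_K$.

\smallskip\noindent\emph{Lower bound. Step 1: Localization.}
Take $Z$ and an $\eps$-ground state from Lemma~\ref{l:center}, with $\sigma=1$, and localize with the functions $\theta(Z-y)$. The localization error is $O(h^2)$. After a translation we obtain a unit vector supported in $|x|\le3R$ with energy at most $e_h(0)+O(h^2)$. The unitaries of Lemma~\ref{l:uv} commute with $x$. It therefore suffices to bound $\HH_K$, for our present $K$, from below on such vectors.

The operator $-\Delta-\phiP$ has the isolated ground state $\psiP$, and $\dot H^1\subset L^6$. By perturbation theory there are absolute constants $\delta,c>0$ with the following property. If $\inf_z\|u-\phiP_z\|_0<2\delta$, then $-\Delta-u$ has a simple lowest eigenvalue $\lambda$, whose normalized eigenfunction $\psi>0$ depends smoothly on $u$, and
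\begin{equation}\label{elgap}
\|\psi\|_{H^2}\le C\,,\qquad-\Delta-u-\lambda\ge c(1-\Delta)\quad\text{on }\psi^\perp\,.
\end{equation}
Let $d'=\inf_z\|\phi_0-\phiP_z\|_0$, with $\phi_0=\zeta\varphi^K$ as in Lemma~\ref{l:local}. We fix $\eta$ so small that, by \eqref{stab2} and \eqref{gap}, $\HH_K$ exceeds $\eP$ by a positive constant on $\{d'\ge\delta/2\}$. Since $\Gamma(d')\le Ch^2K^2=o(h)$, a further localization reduces the problem to unit vectors $\Psi$ supported in $\{|x|\le3R,\ d'\le\delta\}$. From now on $\lambda$, $\psi$ and $\rho=\psi^2$ refer to $u=\phi_0$. They are functions of $\varphi^K$.

\smallskip\noindent\emph{Step 2: The low modes.}
We repeat the proof of Lemma~\ref{l:field} with the field-dependent source $\zeta\rho$. By the Schwarz inequality,
\begin{equation}\label{nonlin}
2\Rea\int_{|k|\le K}dk\,\langle G_{\zeta\rho}(k)\Psi|a_k\Psi\rangle\le\langle N_0^\le\rangle+\langle D_0(\zeta\rho)\rangle\,.
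\end{equation}
By the commutation relations, the left side equals $\langle\int\phi_0\rho-T\rangle$, where $T=\int_{|k|\le K}dk\,[a_k,\overline{G_{\zeta\rho}(k)}]$.

Let $Q$ be the reduced resolvent of $-\Delta-\phi_0$ at $\lambda$. A change $\delta\phi_0$ of the potential changes $\rho$ by $2\psi\,Q(\delta\phi_0\,\psi)$, to first order. Hence
\[
T=2h\int_{|k|\le K}dk\,w(k)^2\big\langle e^{-ik\cdot x}\zeta\psi\big|Q\big|e^{-ik\cdot x}\zeta\psi\big\rangle\,.
\]
By \eqref{elgap}, $Q\le C(1-\Delta)^{-1}$. Moreover, for any $f\in H^1$,
\begin{equation}\label{osc}
\|e^{-ik\cdot x}f\|_{H^{-1}}\le C(1+|k|)^{-1}\|f\|_{H^1}\,.
\end{equation}
Therefore $T\le Ch\ln K$. Note also that $D_0(\zeta\rho)\le D_0(\rho)$, since the Coulomb kernel is positive.

For each field we decompose $\Psi=\psi\Phi+\Xi$, with $\Phi$ independent of $x$ and $\Xi\perp\psi$. We have $\lambda+\int\phi_0\rho-D_0(\rho)=\EP(\psi)$. Thus \eqref{HK}, \eqref{elgap} and \eqref{nonlin} give
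\begin{equation}\label{low}
\langle\HH_K\rangle\ge\Sigma_K-Ch\ln K+\langle\EP(\psi)\rangle+c\|\Xi\|_{H^1}^2+\langle N_0^>\rangle+\langle\mathcal R\rangle\,.
\end{equation}

\smallskip\noindent\emph{Step 3: The high modes.}
The projection onto $\psi$ commutes with the modes $|k|>K$, so $\langle\Phi|N_0^>|\Phi\rangle\le\langle N_0^>\rangle$. We split the first term in \eqref{R} according to
\[
\langle-i\nabla\Psi|A\Psi\rangle=\langle-i\nabla\Xi|A\Psi\rangle+\langle-i\nabla\psi\,\Phi|A\Xi\rangle+\langle-i\nabla\psi\,\Phi|A\psi\Phi\rangle\,.
\]
By \eqref{Abound}, the first term is bounded by $CK^{-1/2}\|\Xi\|_{H^1}\langle N_0^>\rangle^{1/2}$.

The second term equals $\langle\int dk\,u_ka_k^\dagger\Phi|\Xi\rangle$, with $u_k=-iB_x(k)\,k\cdot\nabla\psi$. By \eqref{elgap} and \eqref{osc}, $\|u_k\|_{H^{-1}}\le C\sqrt h\,w(k)|k|^{-2}$. Normal ordering gives, for fixed $\varphi^K$,
\[
\Big\|\int dk\,u_ka_k^\dagger\Phi\Big\|_{H^{-1}}^2\le\|\Phi\|^2\int dk\,\|u_k\|_{H^{-1}}^2+\Big(\int dk\,\|u_k\|_{H^{-1}}\|a_k\Phi\|\Big)^2.
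\]
The second term is thus bounded by $C\|\Xi\|_{H^1}(hK^{-2}+K^{-3}\langle N_0^>\rangle)^{1/2}$.

In the third term we use that $\psi$ is real, so that $|\int dx\,e^{ik\cdot x}\psi\,k\cdot\nabla\psi|=\frac12k^2|\tilde\rho(k)|$. This term is therefore bounded by $\frac12\langle D^>(\rho)\rangle^{1/2}\langle N_0^>\rangle^{1/2}$.

Together with the bound on $\langle A^2\rangle$ in \eqref{Abound}, these estimates show that, for large $K$,
\[
\langle\mathcal R\rangle\ge-c\|\Xi\|_{H^1}^2-\langle N_0^>\rangle-2\langle D^>(\rho)\rangle-Ch\,.
\]
Finally, for every $z$,
\[
D^>(\rho)\le2D^>(\rhoP)+CK^{-2}\|\rho-\rhoP_z\|_2^2\le o(h)+CK^{-2}\|\psi-\psiP_z\|_{H^1}^2\,.
\]
By \eqref{stab}, this implies $\EP(\psi)-2D^>(\rho)\ge\eP-o(h)$ for small $h$. Inserting the last estimates in \eqref{low}, we obtain $\langle\HH_K\rangle\ge\eP+\Sigma_K-Ch\ln K$. This proves \eqref{logclaim}, and with it Theorem~\ref{t:log}.

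\end{document}
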